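\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Pointwise Convergence On Closed Manifolds]
{On The Regularity Required For Pointwise Convergence Of The Schr\"odinger
Evolution On Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B25, 42B37, 35Q41, 58J40}
\keywords{Schr\"odinger maximal function, closed manifolds, divergence sets.}

\begin{abstract}
Carleson's problem asks for which $s$ the solution of the Schr\"odinger equation
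with datum in $H^s$ converges almost everywhere to that datum. On a general closed
Riemannian manifold of dimension $n\ge4$, the best sufficient condition has been
$s>1$. We prove that $s>1-\frac1{2(n+1)}$ is always enough, and that every such
manifold carries a smooth metric for which convergence fails when
$s<1-\frac1{2(n-2)}$. The worst-case exponent is therefore
$1-\frac1{2n}+O(n^{-2})$, and flat tori are not extremal. For measures of dimension
$\alpha\in[2,n/2]$ we find the worst-case exponent exactly: it is $(n+1-\alpha)/2$.
\end{abstract}

\maket\title

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge2$, with smooth
metric and Laplace--Beltrami operator $\Delta\le0$. We put
\[
\|f\|_{H^s}=\|(1-\Delta)^{s/2}f\|_2,\qquad S_t=\e^{\ii t\Delta},
\]
so that $u(x,t)=S_tf(x)$ solves $\ii\partial_tu+\Delta u=0$ with $u(\cdot,0)=f$.
Let $P_N$, $N=1,2,4,\dots$, be a smooth Littlewood--Paley decomposition for
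$\sqrt{-\Delta}$. The pointwise value $S_tf(x)$ always means the sum of the series
$\sum_NS_tP_Nf(x)$, also when $t=0$. Carleson's problem is to find the values of
$s$ for which every $f\in H^s$ satisfies
\begin{equation}\label{conv}
\lim_{t\to0^+}S_tf(x)=f(x)
\end{equation}
almost everywhere.

In $\R^n$ the answer is known. On the line it is $s\ge1/4$ (\cite{C}, \cite{DK}).
In higher dimensions Sj\"olin \cite{Sj} and Vega \cite{V} showed that $s>1/2$ is
enough, and Gigante and Soria \cite{GS} proved that $1/4$ is still the right
exponent if convergence is measured in quadratic mean over concentric spheres. For
(\ref{conv}) itself the critical exponent is $\frac n{2(n+1)}$, by the work of
Bourgain \cite{B}, Du, Guth and Li \cite{DGL}, and Du and Zhang \cite{DZ}. The
endpoint is treated in the recent preprints \cite{O}.

On a closed manifold a wave may return to the same region many times, and much less
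is known. Cowling's abstract theorem \cite{Co} gives convergence for $s>1$. Wang and
Zhang \cite{WZ} lowered this to $3/4$ for $n=2$ and to $9/10$ for $n=3$. We know of
no improvement valid for all metrics when $n\ge4$. The largest known lower bound
comes from the standard torus $\T^n=(\R/2\pi\Z)^n$, whose critical exponent was
recently shown to be $\frac n{n+2}$ (see \cite{CGZ} and \cite{FT} for the necessity,
and \cite{CLS} for the sufficiency).

The associated maximal function is $S^\ast f=\sup_{0<t<1}|S_tf|$. Our main result
improves the sufficient condition in every dimension, and shows that in high
dimensions the gain is asymptotically the best possible.

\begin{theorem}\label{main}
Let $\sigma_2=\frac7{10}$, $\sigma_3=\frac56$, and $\sigma_n=1-\frac1{2(n+1)}$ for
$n\ge4$.
\begin{enumerate}
\item[(i)] If $s>\sigma_n$, then on every closed Riemannian manifold of dimension
$n$ the operator $S^\ast$ is bounded from $H^s$ into $L^2$, and {\rm(\ref{conv})}
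holds almost everywhere for every $f\in H^s$.
\item[(ii)] Every closed manifold of dimension $n\ge4$ carries a smooth metric with
the following property. For each $0\le s<1-\frac1{2(n-2)}$ there is $f\in H^s$ such
that $\limsup_{t\to0^+}|S_tf|=\infty$ almost everywhere in a nonempty open set. On
$\T^n$ this metric can be taken arbitrarily close to the standard one in $C^\infty$.
\end{enumerate}
\end{theorem}

Thus the supremum of the critical exponents of all closed $n$-dimensional manifolds is
\[
1-\frac1{2n}+O(n^{-2}).
\]
It is smaller than $1$ for every $n$, and larger than $\frac n{n+2}$ for every
$n\ge4$. We do not determine its exact value.

For sets of lower dimension we do obtain an exact answer. Let $0<\alpha\le n$. A
positive Borel measure $\mu$ is called $\alpha$-dimensional if
$\mu(B(x,r))\le Cr^\alpha$ for all balls. Let $s(g,\alpha)$ be the infimum of those
$s$ such that (\ref{conv}) holds $\mu$-almost everywhere for all $f\in H^s$ and all
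$\alpha$-dimensional $\mu$.

\begin{theorem}\label{fractal}
{\rm(i)} On every closed Riemannian manifold,
\[
s(g,\alpha)\le\frac{n+1-\alpha}2+\frac\alpha{2(n+1)},
\]
and the last term may be omitted if $\alpha\le n/2$.

{\rm(ii)} Every closed manifold of dimension $n\ge3$ carries a smooth metric such
that $s(g,\alpha)\ge(n+1-\alpha)/2$ for all $\alpha\in[2,n]$.
\end{theorem}

By Frostman's lemma, if $\frac n4+\frac12<s<\frac{n-1}2$, the supremum over all
metrics and all $f\in H^s$ of the Hausdorff dimension of the set where (\ref{conv})
fails is exactly $n+1-2s$. In $\R^n$ the corresponding number is $n-2s$
(see \cite{BBCR}).

The positive statements come from estimates on short time intervals. The first of
these says that the Du--Zhang inequality holds for every metric.

\begin{theorem}\label{short}
Let $\mu$ be $\alpha$-dimensional and $\eps>0$. There is a constant $C$ such that,
for every $N$ and every interval $I$ of length $1/N$,
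\begin{equation}\label{shortone}
\int\sup_{t\in I}|S_tP_Nf|^2\de\mu\le CN^{n-\alpha+\frac\alpha{n+1}+\eps}\|f\|_2^2 .
\end{equation}
The term $\frac\alpha{n+1}$ may be omitted if $\alpha\le n/2$. Moreover, for every
Borel set $E\subset M$,
\begin{equation}\label{shorttwo}
\int_E\sup_{t\in I}|S_tP_Nf|^2\de x\le CN^\eps(N^n|E|)^{\frac2{n+3}}\|f\|_2^2 .
\end{equation}
\end{theorem}

To deduce part (i) of Theorems \ref{main} and \ref{fractal}, divide $[0,1]$ into $N$
intervals of length $1/N$. Adding up (\ref{shortone}) costs a factor $N$, that is,
half a derivative. For $n=2,3$, partition $M$ into sets $E_I$ on which the supremum
over $[0,1]$ is attained in $I$. Since
$\sum_I|E_I|^{2/(n+3)}\le CN^{(n+1)/(n+3)}$, inequality (\ref{shorttwo}) gives the
exponent $\frac{3n+1}{2(n+3)}$, which is $\sigma_n$. In each case we get
$\sum_N\|S^\ast P_Nf\|_{L^2(\mu)}\le C\|f\|_{H^s}$. Hence for $\mu$-almost every $x$
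the series defining $S_tf(x)$ converges uniformly in $t\in[0,1]$, and its sum is
continuous in $t$.

Theorem \ref{short} is local, so it also applies to open manifolds, to boundary value
problems and to operators with a potential.

\begin{corollary}\label{corol}
Let $M$ be any smooth Riemannian manifold of dimension $n\ge2$, not necessarily
complete. Let $V$ be smooth and real, and let $H\ge0$ be a self-adjoint extension of
$-\Delta+V$ on $C_0^\infty(M)$. Suppose that $0\le\kappa\le1/2$ and that
\[
\|\chi\e^{-\ii tH}f\|_{L^2(M\times[0,1])}\le C_\chi\|(1+H)^{-\kappa/2}f\|_2
\]
for every $\chi\in C_0^\infty(M)$. If $s>1-\kappa-\frac1{2(n+1)}$ and $f$ is in the
domain of $H^{s/2}$, then $\e^{-\ii tH}f\to f$ almost everywhere as $t\to0^+$.
\end{corollary}

The hypothesis always holds with $\kappa=0$. For nontrapping compactly supported
perturbations of the Euclidean metric it holds with $\kappa=1/2$ (see \cite{D}), and
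we obtain the Euclidean condition $s>\frac n{2(n+1)}$.

\medskip
\noindent{\bf Proof.}
Let $f_N$ be the spectral projection of $f$ onto $N^2\le1+H<4N^2$, and let
$u=\e^{-\ii tH}f_N$. Take $\chi$ supported in a small ball, and regard a neighborhood
of this ball as part of a closed manifold. There $v=\chi u$ satisfies
$\ii\partial_tv+\Delta v=F$, where $F=[\Delta,\chi]u+Vv$.

Fix $\frac n{2(n+1)}<\sigma<\frac12$ and put $\|v\|_\ast=\|(1-N^{-2}\Delta)v\|_2$.
Summing (\ref{shortone}) over dyadic frequencies $N'$, with $O(N'/N)$ time intervals
when $N'>N$, gives
$\|\sup_{|t|\le1/N}|S_t\varphi|\|_2\le CN^\sigma\|\varphi\|_\ast$. Apply Duhamel's
formula on an interval $I$ of length $1/N$, and average over the initial time in $I$.
We get
\[
\Big\|\sup_{t\in I}|v|\Big\|_2^2\le
CN^{2\sigma+1}\int_I\big(\|v\|_\ast^2+N^{-2}\|F\|_\ast^2\big)\de t .
\]
By interior elliptic regularity the integrand is at most
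$C\sum_{j=0}^2\|\tilde\chi(N^{-2}H)^ju\|_2^2$, for a larger cutoff $\tilde\chi$.
Summing over $I$ and using the hypothesis, we find
$\|\sup_{0\le t\le1}|v|\|_2\le CN^{\sigma+1/2-\kappa}\|f_N\|_2$. We conclude by
summing in $N$ as above.
\qed
\medskip

Let us now reduce Theorem \ref{short} to an oscillatory integral. We use the
parametrix of Burq, G\'erard and Tzvetkov \cite[Corollary 2.4 and Lemma 2.7]{BGT}.
In a chart we write $G(x)=(g^{ij}(x))$, extended to $\R^n$ so as to be the identity
outside a compact set.

\begin{lemma}\label{parametrix}
Let $c_0>0$ be small enough. For $|t|\le c_0/2$ the function $S_{t/N}P_Nf$ is, up to
an error bounded pointwise by $C\|f\|_2$, a sum of a bounded number of terms which in
local coordinates have the form $N^{n/2}Th(x,t)$. Here $\|h\|_2\le C\|f\|_2$ and
\[
Th(x,t)=\int\e^{\ii N\phi(x,t,\xi)}a(x,t,\xi)h(\xi)\de\xi .
\]
The amplitude $a$ stays in a bounded subset of
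$C_0^\infty(\R^n\times(-c_0,c_0)\times\tau_0)$, where $\tau_0$ is a unit cube. The
phase is defined on $\R^n\times[-2c_0,2c_0]\times3\tau_0$ by
\begin{equation}\label{eikonal}
\partial_t\phi=-G(x)\nabla_x\phi\cdot\nabla_x\phi,\qquad\phi(x,0,\xi)=x\cdot\xi,
\end{equation}
and all the derivatives of $\phi-x\cdot\xi$ are bounded.
\end{lemma}

In particular $\partial_x\partial_\xi\phi=\mathrm{Id}+O(c_0)$. Linearize the supremum
by a Borel function $t(x)$, and let $\nu$ be the image of $\mu$ (or of the volume
restricted to $E$) under $x\mapsto(x,t(x))$. After dividing by a constant,
\begin{equation}\label{frostman}
\nu(B(z,r))\le r^\alpha\quad(z\in\R^{n+1},\ r>0),\qquad m:=\nu(\R^{n+1})\le1 .
\end{equation}
So it is enough to prove, for all such $\nu$, that
\begin{equation}\label{goal}
\int|Th|^2\de\nu\le C_\eps N^\eps\Lambda\|h\|_2^2,
\end{equation}
with each of the following three values of $\Lambda$:
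\begin{equation}\label{three}
N^{-\frac{n\alpha}{n+1}};\qquad
N^{-\alpha}\ \text{ if }\alpha\le\tfrac n2;\qquad
N^{-\frac{n(n+1)}{n+3}}m^{\frac2{n+3}}\ \text{ if }\alpha=n .
\end{equation}

Our proof follows the scheme of Du and Zhang \cite{DZ}, which rests on the
broad--narrow method of Bourgain and Guth \cite{BG}. The rescaling of variable phases
comes from \cite{BG} and \cite{GHI}, and the use of Euclidean decoupling at small
scales from \cite{BHS} and \cite{ILX}.

The counterexamples start, like the argument in \cite{GS}, from a separation of
variables. There the angular frequency produces a repulsive potential. We choose the
metric so that it produces a harmonic oscillator, whose coherent states never spread.
In three variables such a state sweeps out an open set in unit time. In the remaining
variables we use an exponential sum of the kind introduced in \cite{BBCRV}, \cite{B}
and \cite{LR}. Products of these sums with wave packets in several variables appear,
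for short times in $\R^n$, in \cite{DKWZ}.

Inequality (\ref{goal}) is proved in Sections 2 to 5, and the counterexamples are
given in Sections 6 and 7. We need two more known results. In both, $k$ is either $0$
or $n-1$, and
\begin{equation}\label{pq}
p=\frac{2(k+2)}k,\qquad q=\frac{2(n+k+3)}{n+k+1},\qquad r=\frac q{k+2}.
\end{equation}
Thus $p=\infty$ if $k=0$, and $r\le2$ in both cases.

\begin{lemma}[Bourgain and Demeter]\label{decoupling}
Let $A$ be a symmetric matrix with eigenvalues in $[1/C,C]$. Let the points
$\zeta_\sigma\in B(0,C)\subset\R^n$ be $1/(CK)$-separated and lie within $C/K$ of an
affine subspace of dimension $k$. If $\widehat{U_\sigma}$ is supported within $K^{-2}$
of $\{(\zeta,-A\zeta\cdot\zeta):|\zeta-\zeta_\sigma|\le C/K\}$, then
\[
\Big\|\sum_\sigma U_\sigma\Big\|_{L^p(\R^{n+1})}^2\le
C_\eps K^\eps\sum_\sigma\|U_\sigma\|_{L^p(\R^{n+1})}^2 .
\]
\end{lemma}

For $k=0$ the sum has a bounded number of terms. For $k=n-1$, an affine change of
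variables reduces to $A=\mathrm{Id}$ and to the hyperplane $\zeta_n=0$. One then
applies \cite[Theorem 1.1]{BD} in $\R^n$ with the $n$-th variable frozen, followed by
Minkowski's inequality.

\begin{lemma}[Lee; Bennett, Carbery and Tao]\label{multilinear}
For $0\le j\le k+1$ and $u=(u',u_{n+1})\in\R^{n+1}$, let
$U_jh(u)=\int_{\R^n}\e^{\ii\lambda\varphi_j(u,\omega)}b_j(u,\omega)h(\omega)\de\omega$,
where $b_j$ and $\varphi_j$ stay in bounded subsets of $C_0^\infty$ and $C^\infty$.
Suppose that
\[
\partial_{u_{n+1}}\varphi_j=-A_j(u)\nabla_{u'}\varphi_j\cdot\nabla_{u'}\varphi_j,
\]
with $A_j$ smooth and uniformly positive definite, and that
$\partial_{u'}\partial_\omega\varphi_j$ is sufficiently close to the identity. Suppose
also that the $k+2$ points $A_j(u)\nabla_{u'}\varphi_j(u,\omega_j)$ span a simplex of
$(k+1)$-dimensional volume at least $c>0$ whenever
$(u,\omega_j)\in\operatorname{supp}b_j$ for all $j$. Then, for $\lambda\ge1$,
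\[
\int\prod_j|U_jh_j|^r\de u\le C_\eps\lambda^{\eps-n-1}\prod_j\|h_j\|_2^r .
\]
\end{lemma}

This is a special case of \cite[Theorem 1.1]{L} when $k=0$, and of
\cite[Theorem 6.2]{BCT} when $k=n-1$.

\section{Localization of $T$}

Fix $k\in\{0,n-1\}$ and, with the notation (\ref{pq}), put
\[
\beta=1-\frac2p=\frac2{k+2},\qquad\gamma=1-\frac2q=\frac2{n+k+3}.
\]
Let $0<\eps<1/4$ and $W=N^\eps$. Let $K$ be a large integer, depending on $\eps$ but
not on $N$. We may assume that $N$ is large and that $\|h\|_2=1$. Constants written
$C$ do not depend on $K$, those implicit in $\lesssim$ may, and exponents written
$C_n$ depend only on $n$. A term is called negligible if it is $O(N^{-j})$ for every
$j$. Only polynomially many such terms will occur, so we omit them from the
inequalities.

Divide $\tau_0$ into $K^n$ equal cubes, its children, and repeat. For a cube $\tau$
with side $\rho$ and center $\xi_\tau$ put $\lambda=N\rho^2$. We stop at the last
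generation with $\lambda\ge W^2$, for which $\lambda<K^2W^2$.

To each $\tau$ we attach the coordinates
\[
w=(w',w_{n+1})=\big(N\rho\,\nabla_\xi\phi(x,t,\xi_\tau),\ N\rho^2t\big).
\]
Since $\partial_x\partial_\xi\phi$ is close to the identity, this change of variables
has an inverse $(x,t)=\Theta_\tau(w)$, with Jacobian comparable to
$J=N^{-n-1}\rho^{-n-2}$. For $\omega\in[-1,1]^n$ define
\[
\Phi(w,\omega)=N\big[\phi(\Theta_\tau w,\xi_\tau+\rho\omega)
-\phi(\Theta_\tau w,\xi_\tau)\big],\qquad
b(w,\omega)=a(\Theta_\tau w,\xi_\tau+\rho\omega),
\]
and let $\mathcal F\varphi(w)=\int\e^{\ii\Phi(w,\omega)}b(w,\omega)\varphi(\omega)\de\omega$.

If $\sigma$ is $\tau$ or a child of $\tau$, write $T_\sigma=T(h\mathbf1_\sigma)$. Let
$\tilde\sigma=\rho^{-1}(\sigma-\xi_\tau)$, with center $\omega_\sigma$, and put
\[
h_\sigma(\omega)=\rho^n(h\mathbf1_\sigma)(\xi_\tau+\rho\omega),\qquad
F_\sigma=\mathcal Fh_\sigma .
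\]
Then
\begin{equation}\label{rescale}
|T_\sigma(\Theta_\tau w)|=|F_\sigma(w)|,\qquad
\|h_\sigma\|_2^2=\rho^n\|h\|_{L^2(\sigma)}^2 .
\end{equation}

Tile the $w$-space by cubes $\square$ of side $W$. A \emph{$\tau$-cell} is a set
$Q=\Theta_\tau(\square)$ which meets the $(x,t)$-support of $a$. We write
$Q^\ast=\Theta_\tau(3\square)$, and $w_Q$ for the center of $\square$.

\begin{lemma}\label{geometry}
The following statements hold uniformly in $\tau$.
\begin{enumerate}
\item[(i)] For all multi-indices $i,j$,
\[
|\partial_w^i\partial_\omega^j(\Phi-w'\cdot\omega)|\le C_{ij}\lambda^{1-|i|},\qquad
|\partial_w^i\partial_\omega^jb|\le C_{ij}\lambda^{-|i|}.
\]
\item[(ii)] The map $\zeta_w(\omega)=\nabla_{w'}\Phi(w,\omega)$ satisfies
$\partial_\omega\zeta_w=\mathrm{Id}+O(c_0)$, and
$\partial_{w_{n+1}}\Phi=-A(w)\zeta_w\cdot\zeta_w$. Here $A$ is uniformly positive
definite and $|\partial^iA|\le C_i\lambda^{-|i|}$.
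\item[(iii)] The image under $\Theta_\tau$ of a cube of side $L$ has $\nu$-measure at
most $C\rho^{-1}(L/N\rho)^\alpha$.
\item[(iv)] Let $\sigma$ be a child of $\tau$, $Q$ a $\tau$-cell and $P$ a
$\sigma$-cell. If $K$ is large and $Q^\ast$ meets $P$, then $Q^\ast\subset P^\ast$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
Let $x=X(y,t)$ solve $\nabla_\xi\phi(x,t,\xi_\tau)=y$. Then
$\Theta_\tau w=(X(y,t),t)$ with $y=\rho w'/\lambda$ and $t=w_{n+1}/\lambda$. Taylor's
formula in $\xi$ gives $\Phi=w'\cdot\omega+\lambda\psi(y,t,\omega)$, where all the
derivatives of $\psi$ are uniformly bounded. This and the chain rule prove (i).

For (ii), write $\nabla_x\phi(x,t,\xi_\tau+\rho\omega)=\eta_0+\rho\eta$, where
$\eta_0$ is the value at $\omega=0$. Differentiating the equation for $X$ and using
(\ref{eikonal}), we get $\partial_tX=2G\eta_0$. Hence
$\zeta_w=(\partial_yX)^{\top}\eta$, and
\[
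\partial_{w_{n+1}}\Phi=\rho^{-2}\big[2\rho G\eta_0\cdot\eta
-G(\eta_0+\rho\eta)\cdot(\eta_0+\rho\eta)+G\eta_0\cdot\eta_0\big]=-G\eta\cdot\eta .
\]
Both $\partial_yX$ and $\partial_\omega\eta$ are $\mathrm{Id}+O(c_0)$, so (ii) holds
with $A=(\partial_yX)^{-1}G(\partial_yX)^{-\top}$.

In the coordinates $(y,t)$, the set in (iii) is covered by $C/\rho$ balls of radius
$L/N\rho$. Since $X$ is Lipschitz, (\ref{frostman}) gives (iii). Finally,
\[
\Theta_\sigma^{-1}\Theta_\tau(w)=
\big(K^{-1}\nabla_\omega\Phi(w,\omega_\sigma),\ K^{-2}w_{n+1}\big).
\]
By (i) this map has Lipschitz constant at most $C/K$, which gives (iv).
\qed
\medskip

On a single cell the coefficients can be frozen. Let $0\le\chi_Q\le1$ be a smooth
function adapted to $3\square$ and equal to $1$ on $\square$.

\begin{lemma}\label{frozen}
Let $Q=\Theta_\tau(\square)$ be a $\tau$-cell, and let $\sigma$ be $\tau$ or a child
of $\tau$. Up to an error which is negligible in $L^2\cap L^\infty$, the function
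$\chi_QF_\sigma$ has Fourier transform supported within $K^{-2}$ of
\[
\Sigma=\{(\zeta,-A(w_Q)\zeta\cdot\zeta):\zeta\in\zeta_{w_Q}(\tilde\sigma)\}.
\]
Moreover, for each $0<l\le2$,
\begin{equation}\label{constant}
\|F_\sigma\|_{L^\infty(\square)}\lesssim\|F_\sigma\|_{L^l(3\square)} .
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
On $3\square$ write
$\Phi(w,\omega)=\Phi(w_Q,\omega)+(w-w_Q)\cdot\nabla_w\Phi(w_Q,\omega)+R$. Since
$\lambda\ge W^2$, we have $|\partial_w^i(\e^{\ii R}b\chi_Q)|\le C_iW^{-|i|}$. For
$\omega\in\tilde\sigma$ the vector $\nabla_w\Phi(w_Q,\omega)$ lies in $\Sigma$.
Integration by parts in $w$ therefore gives, for every $j$,
\[
|\widehat{\chi_QF_\sigma}(v)|\le C_jW^{n+1}(1+W\operatorname{dist}(v,\Sigma))^{-j}.
\]
This proves the first claim. As $\Sigma$ is bounded, Bernstein's inequality gives
\[
\|\chi_QF_\sigma\|_\infty\lesssim\|\chi_QF_\sigma\|_2\le
\|\chi_QF_\sigma\|_\infty^{1-l/2}\|\chi_QF_\sigma\|_l^{l/2},
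\]
and (\ref{constant}) follows.
\qed

\section{Boundedness of the narrow part}

Let $Q$ be a $\tau$-cell, where $\tau$ is not in the last generation. Call a child
$\sigma$ of $\tau$ \emph{significant} for $Q$ if
\[
\|T_\sigma\|_{L^p(Q)}\ge\tfrac12K^{-n}\|T_\tau\|_{L^p(Q)} .
\]
The cell is \emph{narrow} if the points $\zeta_{w_Q}(\omega_\sigma)$, with $\sigma$
significant, lie within $C_0/K$ of an affine subspace of dimension $k$. Here $C_0$
depends only on $n$ and is fixed in the next section. All other cells, including all
those of the last generation, are \emph{broad}. Define
\[
E_\tau=\sum_Q\nu(Q^\ast)^\beta\|T_\tau\|_{L^p(Q)}^2,
\]
the sum being over all $\tau$-cells, and let $B_\tau$ be the same sum over the broad
ones.

\begin{proposition}\label{narrow}
If $K$ is large enough, then for every $\tau$ not in the last generation,
\[
E_\tau\le B_\tau+K^\eps\sum_{\sigma\text{ child of }\tau}E_\sigma .
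\]
\end{proposition}

\noindent{\bf Proof.}
Let $Q$ be narrow. The children which are not significant contribute at most half of
$\|T_\tau\|_{L^p(Q)}$. By Lemmas \ref{geometry}(ii) and \ref{frozen}, we may apply
Lemma \ref{decoupling} to the functions $\chi_QF_\sigma$ with $\sigma$ significant.
This gives
\[
\|T_\tau\|_{L^p(Q)}^2\le CK^{\eps/2}\sum_\sigma\|T_\sigma\|_{L^p(Q^\ast)}^2 .
\]
Fix $\sigma$ and let $P$ run over the $\sigma$-cells. We use the fact that $p\ge2$,
then H\"older's inequality, the bounded overlap of the sets $Q^\ast$ and
Lemma \ref{geometry}(iv):
\begin{align*}
\sum_Q\nu(Q^\ast)^\beta\|T_\sigma\|_{L^p(Q^\ast)}^2
&\le\sum_P\sum_{Q^\ast\cap P\ne\emptyset}
\nu(Q^\ast)^{1-2/p}\|T_\sigma\|_{L^p(Q^\ast\cap P)}^2\\
&\le C\sum_P\nu(P^\ast)^{1-2/p}\|T_\sigma\|_{L^p(P)}^2=CE_\sigma .
\end{align*}
The constants do not depend on $K$, so their product is at most $K^{\eps/2}$ for
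large $K$.
\qed
\medskip

From now on $K$ is fixed.

\section{Boundedness of the broad part}

Tile the $w$-space by cubes $D$ of side $c\lambda$, where $c>0$ is a small constant
depending on $K$. Keep only those which contain the point $w_Q$ of some $\tau$-cell.
We first localize the data to these cubes.

\begin{lemma}\label{packets}
For each child $\sigma$ of $\tau$ there are functions $h_{\sigma,D}$, supported in
$2\tilde\sigma$, such that $F_\sigma-\mathcal Fh_{\sigma,D}$ is negligible on $4D$ and
$\sum_D\|h_{\sigma,D}\|_2^2\lesssim\|h_\sigma\|_2^2$.
\end{lemma}

\noindent{\bf Proof.}
Take $\chi\in C_0^\infty(2\tilde\sigma)$ equal to $1$ on $\tilde\sigma$. Expanding in
Fourier series on $[-\pi,\pi]^n$, write
$h_\sigma=\chi\sum_{v\in\Z^n}c_v\e^{-\ii v\cdot\omega}$. By Lemma \ref{geometry}(i),
\[
\nabla_\omega(\Phi-v\cdot\omega)=w'-v+O(\lambda),
\]
and the higher derivatives in $\omega$ are $O(\lambda)$. Hence
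$|\mathcal F(\chi\e^{-\ii v\cdot\omega})(w)|\lesssim|w'-v|^{-j}$ for every $j$,
provided that $|w'-v|\ge C\lambda$. Define $h_{\sigma,D}$ by keeping only the terms
with $|v-w_D'|\le2C\lambda$, where $w_D$ is the center of $D$. The error is negligible
because $\lambda\ge N^{2\eps}$. Each $v$ is kept for $\lesssim1$ cubes, since all the
cubes lie in $|w_{n+1}|\le2c_0\lambda$.
\qed

\begin{proposition}\label{broad}
For every cube $\tau$ of side $\rho$,
\[
B_\tau\lesssim W^{C_n}\big(\rho^{-1-\alpha}N^{-\alpha}\big)^{\beta-\gamma}
\min(m,\rho^{\alpha-1})^\gamma J^{1-\beta}\rho^n\|h\|_{L^2(\tau)}^2 .
\]
\end{proposition}

\noindent{\bf Proof.}
Let $\mathcal Q_D$ be the set of broad cells with $w_Q\in D$, and put
$H_D^2=\sum_\sigma\|h_{\sigma,D}\|_2^2$. (For this purpose the cubes of the last
generation are also divided into children.) We claim that
\begin{equation}\label{claim}
\Big(\sum_{Q\in\mathcal Q_D}\|T_\tau\|_{L^p(Q)}^q\Big)^{2/q}
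\lesssim W^{C_n}J^{2/p}H_D^2 .
\end{equation}
In the last generation this is immediate, because $|F_\tau|\lesssim H_D$ on $4D$ and
there are $\lesssim W^{n+1}$ cells.

Otherwise, given $Q\in\mathcal Q_D$, choose significant children
$\sigma_0,\dots,\sigma_{k+1}$ for which the simplex with vertices
$\zeta_{w_Q}(\omega_{\sigma_j})$ has the largest volume. By maximality, no significant
point is farther from the affine hull of a face than the opposite vertex is. Since $Q$
is not narrow, all the heights of the simplex exceed $C_0/K$. Its volume is therefore
at least $(C_0/K)^{k+1}/(k+1)!$.

Fix $C_0$ so large that moving each vertex by $4\sqrt n/K$ reduces the volume by at
most one half. This is possible because the barycentric coordinates change by at most
$4\sqrt n/C_0$. If $c$ is small, Lemma \ref{geometry} gives
\[
|\zeta_w(\omega_j)-\zeta_{w_Q}(\omega_{\sigma_j})|\le4\sqrt n/K
\qquad(w\in4D,\ \omega_j\in3\tilde\sigma_j).
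\]
Thus the points $A(w)\zeta_w(\omega_j)$ span a simplex of volume $\gtrsim1$. The same
is true if in the $j$-th point $w$ is replaced by $w+e_j$ with $|e_j|\le CW$, since
this moves the point by $O(W/\lambda)=O(1/W)$.

There are $\lesssim1$ possible tuples $(\sigma_j)$, so we may consider only the cells
with a given tuple. By the definition of significance and (\ref{constant}) with $l=r$,
\[
\|T_\tau\|_{L^p(Q)}^q\lesssim W^{C_n}J^{q/p}\prod_j\int_{3\square}|F_{\sigma_j}|^r .
\]
Write the $j$-th variable of integration as $w+e_j$, with $e_0=0$, and sum over the
cells. We obtain
\[
\sum_Q\|T_\tau\|_{L^p(Q)}^q\lesssim W^{C_n}J^{q/p}\sup_{|e_j|\le CW}
\int_{2D}\prod_j|\mathcal Fh_{\sigma_j,D}(w+e_j)|^r\de w .
\]
Now put $w=w_D+\lambda u$ and use the phases
\[
\varphi_j(u,\omega)=\lambda^{-1}\big[\Phi(w_D+e_j+\lambda u,\omega)-\Phi(w_D,\omega)\big].
\]
The factor $\e^{\ii\Phi(w_D,\omega)}$ is absorbed in the data, and the amplitudes are
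cut off to $w\in3D$, $\omega\in3\tilde\sigma_j$. By Lemma \ref{geometry} and the
preceding paragraph, Lemma \ref{multilinear} applies. The last integral is thus
$\lesssim\lambda^\eps H_D^q\le WH_D^q$, which proves (\ref{claim}).

By H\"older's inequality, the contribution of $\mathcal Q_D$ to $B_\tau$ is at most
the left side of (\ref{claim}) multiplied by
\[
\Big(\sum_{Q\in\mathcal Q_D}\nu(Q^\ast)^{\beta/\gamma}\Big)^\gamma
\lesssim\max_Q\nu(Q^\ast)^{\beta-\gamma}\,\nu(\Theta_\tau(2D))^\gamma .
\]
Lemma \ref{geometry}(iii) gives $\nu(Q^\ast)\lesssim W^n\rho^{-1-\alpha}N^{-\alpha}$
and $\nu(\Theta_\tau(2D))\lesssim\min(m,\rho^{\alpha-1})$. Finally,
$\sum_DH_D^2\lesssim\rho^n\|h\|_{L^2(\tau)}^2$ by Lemma \ref{packets} and
(\ref{rescale}).
\qed

\section{Boundedness of $T$}

\begin{proposition}
Inequality {\rm(\ref{goal})} holds with each of the values {\rm(\ref{three})}.
\end{proposition}

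\noindent{\bf Proof.}
We begin with the first and third values. For the third we may assume $m\ge N^{-n}$,
since otherwise the bound $|Th|\le C\|h\|_2$ suffices. Negligible terms are then
harmless in both cases.

A $\tau_0$-cell $Q$ has $\nu(Q)\le C(W/N)^\alpha$. By (\ref{constant}) and H\"older's
inequality,
\[
\int_Q|Th|^2\de\nu\lesssim
W^{C_n}N^{(n+1-\alpha)(1-\beta)}\nu(Q)^\beta\|Th\|_{L^p(Q^\ast)}^2 .
\]
Every $\tau_0$-cell $P\subset Q^\ast$ satisfies $Q\subset P^\ast$. Hence
\[
\int|Th|^2\de\nu\lesssim W^{C_n}N^{(n+1-\alpha)(1-\beta)}E_{\tau_0}.
\]
Iterating Proposition \ref{narrow} gives
$E_{\tau_0}\le\sum_\tau\rho^{-\eps}B_\tau\le W\sum_\tau B_\tau$, where $\tau$ runs over
the $O(\log N)$ generations. The cubes of one generation are disjoint, so
Proposition \ref{broad} yields
\[
\int|Th|^2\de\nu\lesssim W^{C_n}N^{-\alpha(1-\gamma)}
\sup_{0<\rho\le1}\rho^{d}\min(m,\rho^{\alpha-1})^\gamma,
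\]
where
\[
d=(n+2)\beta-2-(1+\alpha)(\beta-\gamma).
\]
If $k=n-1$, then $\gamma=\frac1{n+1}$, $\beta=2\gamma$ and $d=(1-\alpha)\gamma$. The
supremum is at most $1$, and we get the first value of $\Lambda$. If $k=0$ and
$\alpha=n$, then $\beta=1$, $\gamma=\frac2{n+3}$ and $d=\frac{n-1}{n+3}>0$. The
supremum is at most $m^\gamma$, and we get the third value. The loss is
$W^{C_n}=N^{C_n\eps}$, with $\eps$ arbitrary.

For the second value we use a $TT^\ast$ argument, as in the Euclidean case. The kernel
of $TT^\ast$ at $z=(x,t)$, $z'=(x',t')$ is an oscillatory integral with phase $N\Psi$,
where $\Psi(\xi)=\phi(z,\xi)-\phi(z',\xi)$. All the derivatives of $\Psi$ are
$O(|z-z'|)$. If $|x-x'|\ge C|t-t'|$ with $C$ large, then $|\nabla\Psi|\ge|z-z'|/4$.
Otherwise (\ref{eikonal}) gives
\[
\nabla^2\Psi=-2(t-t')\big(G(x)+O(c_0)\big),
\]
which is definite when $c_0$ is small. By nonstationary or stationary phase, the kernel
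is $O((1+N|z-z'|)^{-n/2})$. For $\alpha\le n/2$ the integral of this function with
respect to $\nu$ is $O(N^{-\alpha}\log N)$, and Schur's lemma concludes the proof.
\qed
\medskip

This proves Theorem \ref{short}, and with it all the positive statements.

\section{Unboundedness of $S^\ast$ on an open set}

We start with two remarks that serve for both counterexamples. First, the kernel of
$P_N^2$ is $O(N^n(1+N\operatorname{dist}(x,y))^{-n-1})$. By Schur's lemma, every
$\alpha$-dimensional measure satisfies the trace inequality
\begin{equation}\label{trace}
\sum_N\|P_Nf\|_{L^2(\mu)}\le C_s\|f\|_{H^s},\qquad s>(n-\alpha)/2 .
\end{equation}
Second, put $v=(\det g_{ij})^{1/4}$ and $\mathcal L=\sum\partial_ig^{ij}\partial_j$ in
local coordinates. A direct computation gives
\begin{equation}\label{conjugate}
\Delta(U/v)=(\mathcal LU-VU)/v,\qquad V=\mathcal Lv/v .
\end{equation}

\begin{lemma}\label{hump}
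Let $\mu$ be $\alpha$-dimensional and $s>(n-\alpha)/2$. Suppose that for every
$\eta>0$ there are $f\in C^\infty(M)$ and a finite set $\mathcal T\subset(0,\eta)$ such
that
\[
\|f\|_{H^s}\le\eta,\qquad\mu\Big\{\max_{t\in\mathcal T}|S_tf|\le1/\eta\Big\}\le\eta .
\]
Then some $f\in H^s$ satisfies $\limsup_{t\to0^+}|S_tf|=\infty$ $\mu$-almost
everywhere.
\end{lemma}

\noindent{\bf Proof.}
Choose $\eta_j$, and the corresponding $f_j$ and $\mathcal T_j$, recursively so that
\[
\eta_j\Big(1+\sum_{i<j}\#\mathcal T_i\Big)\le2^{-j},\qquad
\frac1{\eta_j}\ge j+\sum_{i<j}\sup_{x,t}|S_tf_i(x)| .
\]
Let $f=\sum f_j$. By (\ref{trace}), the function
$\max_{t\in\mathcal T_j}|S_t\sum_{i>j}f_i|$ has norm $O(2^{-j})$ in $L^2(\mu)$, so it
tends to $0$ almost everywhere. By the Borel--Cantelli lemma, for $\mu$-almost every
$x$ we then have $\max_{t\in\mathcal T_j}|S_tf(x)|\ge j-1$ for all large $j$.
\qed
\medskip

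We also need a linear flow that fills $\T^3$ as fast as possible. Let
$\omega=\delta(1,2^{1/3},2^{2/3})$, where $\delta>0$ is fixed.

\begin{lemma}\label{dense}
For all large $R$, every point of $\T^3$ is within $CR^{-1/2}$ of $u\omega$ for some
$u\in(0,R]$.
\end{lemma}

\noindent{\bf Proof.}
The integer matrix
\[
A=\begin{pmatrix}1&1&1\\2&1&1\\2&2&1\end{pmatrix}
\]
has determinant $1$, and $A\omega=\vartheta\omega$ with $\vartheta=1+2^{1/3}+2^{2/3}$.
Its other eigenvalues are nonreal conjugates, so they have modulus $\vartheta^{-1/2}$.
On the corresponding invariant plane $\Pi$, the norm of $A^j$ is $O(\vartheta^{-j/2})$.

Translate a fundamental cube of $\T^3$ so that all its points have the form
$u\omega+x'$ with $1\le u\le C$, $x'\in\Pi$ and $|x'|\le C$. Its image under $A^j$ is
again a fundamental domain, and consists of points
$\vartheta^ju\omega+O(\vartheta^{-j/2})$. Take the largest $j$ with
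$C\vartheta^j\le R$.
\qed
\medskip

Let $n\ge4$ and put $k=n-4$. Since $\T\times\R$ is diffeomorphic to a punctured plane,
induction shows that $\T\times\R^3\times\T^k$ is diffeomorphic to an open subset of
$\R^n$, and hence of $M$. Call its coordinates $(\theta,y,z)$. Take any smooth metric
on $M$ which for $y\in[-2,2]^3$ is
\begin{equation}\label{metric}
g=\frac{\mathrm d\theta^2}{1+\omega_1^2y_1^2+\omega_2^2y_2^2+\omega_3^2y_3^2}
+|\mathrm dy|^2+|\mathrm dz|^2 .
\end{equation}
On $\T^n$ we may use the standard coordinates, cut off the quadratic term, and take
$\delta$ small. This gives a metric as close to the flat one as we wish. The next
proposition therefore proves Theorem \ref{main}(ii).

\begin{proposition}
For the metric {\rm(\ref{metric})}, the hypothesis of Lemma {\rm\ref{hump}} holds when
$0<s<1-\frac1{2(n-2)}$ and $\mu$ is the volume restricted to
$\Omega=\T\times(-1,1)^3\times\T^k$.
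\end{proposition}

\noindent{\bf Proof.}
Fix $\eta\in(0,1)$. Let $L$ be a large even integer, and put
\[
N=L^{2k+4},\qquad D=N/L=N^{1-\frac1{2(n-2)}},\qquad t_a=2\pi a/D^2\quad(a\in\Z).
\]
Note that $D^2=N^{3/2}L^k$. Let $\mathcal T$ be the set of those $t_a$ which lie in
$(0,\eta)$, so that $\#\mathcal T\le D^2$.

In the variable $y$ we take the solution of
\[
\ii\partial_t\Gamma=\Big(-\Delta_y+N^2\sum\omega_i^2y_i^2\Big)\Gamma,\qquad
\Gamma(y,0)=N^{3/4}\e^{-\frac N2\sum\omega_i(y_i-1)^2}.
\]
This is a translate of the ground state, that is, a coherent state. It keeps its shape
for all times:
\begin{equation}\label{coherent}
|\Gamma(y,t)|=N^{3/4}\e^{-\frac N2\sum\omega_i(y_i-Y_i(t))^2},\qquad
Y_i(t)=\cos(2N\omega_it).
\end{equation}

In the variable $z$ we take $\Psi=1$ if $k=0$, and otherwise
\[
\Psi(z,t)=L^{-k/2}\sum_j\e^{\ii\xi_j\cdot z-\ii|\xi_j|^2t},\qquad
\xi_j=Dj+\frac D2b,\qquad b=(L^{-1},\dots,L^{-k}).
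\]
The sum is over $j\in\Z^k\cap[0,L/(7k)]^k$, and each $\xi_j$ is an integer vector. At
time $t_a$, the phase is congruent modulo $2\pi$ to $j\cdot(Dz-2\pi ab)$ plus a term
independent of $j$.

Given $z$, let $0\le x_i<1$ be the fractional part of $Dz_i/2\pi$. Suppose that
\begin{equation}\label{digits}
a\equiv\sum_{i=1}^k\lfloor Lx_i\rfloor L^{i-1}\pmod{L^k}.
\end{equation}
Then $aL^{-i}$ is within $1/L$ of $x_i$ modulo $1$, for every $i$. So each
$j\cdot(Dz-2\pi ab)$ is within $1$ of $2\pi\Z$, and $|\Psi(z,t_a)|\ge cL^{k/2}$.

Given $y\in(-1,1)^3$, Lemma \ref{dense} with $R=\eta N$ provides
$t_\ast\in(0,\eta/2]$ with $|Y(t_\ast)-y|\le C(\eta N)^{-1/2}$. The interval
$(t_\ast,t_\ast+2\pi N^{-3/2}]$ contains $L^k$ consecutive times $t_a$, so one of them
satisfies (\ref{digits}). On this interval $Y$ moves by $O(N^{-1/2})$. By
(\ref{coherent}),
\begin{equation}\label{large}
\max_{t\in\mathcal T}|\Gamma(y,t)\Psi(z,t)|\ge c_\eta N^{3/4}L^{k/2}=c_\eta D
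\qquad\text{everywhere in }\Omega .
\end{equation}

It remains to compare this product with a true solution. For (\ref{metric}) we have
$\mathcal L=(1+\sum\omega_i^2y_i^2)\partial_\theta^2+\Delta_y+\Delta_z$, and $v$ and
$V$ depend only on $y$. Take $\chi\in C_0^\infty((-2,2)^3)$ equal to $1$ near
$[-1,1]^3$, and define
\[
U=\chi(y)\exp\Big(\ii N\theta-\ii N^2t-\ii\int_0^tV(Y(t'))\de t'\Big)\Gamma(y,t)\Psi(z,t).
\]
Apart from exponentially small terms in which $\chi$ is differentiated,
\[
(\ii\partial_t+\mathcal L-V)U=\big(V(Y(t))-V(y)\big)U .
\]
By (\ref{coherent}), this has norm $O(N^{-1/2})$ in $L^2$, uniformly in $t$.

Let $f=U(\cdot,0)/v$, extended by zero. Then $\|f\|_{H^s}\le CN^s$. By
(\ref{conjugate}) and Duhamel's formula, $\|S_tf-U(\cdot,t)/v\|_2\le CN^{-1/2}$ for
$0\le t\le1$. Hence
\[
\Big\|\max_{t\in\mathcal T}|S_tf-U(\cdot,t)/v|\Big\|_2\le CDN^{-1/2}.
\]
By (\ref{large}) and Chebyshev's inequality, $\max_{\mathcal T}|S_tf|\ge c_\eta'D$ on
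$\Omega$, except on a set of measure at most $C_\eta/N$. Choose
$s<s'<1-\frac1{2(n-2)}$. For $L$ large, the function $N^{-s'}f$ has the required
properties.
\qed

\section{Unboundedness of $S^\ast$ on fractal sets}

Let $n\ge3$, and embed $\T\times\R^{n-1}$ in $M$, with coordinates $(\theta,y)$. Write
$y=(\varrho\cos\varphi,\varrho\sin\varphi,y'')$, so that
$\partial_\varphi=y_1\partial_{y_2}-y_2\partial_{y_1}$. Put $\kappa=(\sqrt5-1)/2$ and
\begin{equation}\label{metrictwo}
\mathcal L=\Delta_y+(1+|y|^2)\partial_\theta^2+2\kappa\,\partial_\varphi\partial_\theta .
\end{equation}
This operator is in divergence form. It is elliptic, because the symbol of
$-\mathcal L$ is at least $\xi_\theta^2+(|\xi_y|-|y||\xi_\theta|)^2$. Take any smooth
metric on $M$ whose coefficients $g^{ij}$ are those of $\mathcal L$ for $|y|\le6$. The
next proposition, together with Lemma \ref{hump}, proves Theorem \ref{fractal}(ii).

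\begin{proposition}
Let $2\le\alpha\le n$. For this metric there is a nonzero $\alpha$-dimensional measure
$\mu$ such that the hypothesis of Lemma {\rm\ref{hump}} holds whenever
$(n-\alpha)/2<s<(n+1-\alpha)/2$.
\end{proposition}

\noindent{\bf Proof.}
Let $\mu_0$ be an Ahlfors regular measure of dimension $\alpha-2$ on a compact set
\[
E\subset\{(\varrho,y''):1\le\varrho\le2,\ |y''|\le1\}\subset\R^{n-2}.
\]
A point, a product of Cantor sets or a cube will do. The measure
$\mathrm d\mu=\mathrm d\theta\,\mathrm d\varphi\,\mathrm d\mu_0$ is
$\alpha$-dimensional.

Let $\eps>0$ be small and $N$ a large integer. Put
\[
\ell=N^{\eps-1},\qquad\tau=N^{-n\eps},\qquad
\mathcal T=\{\pi a/N:a\in\Z,\ 1\le a\le\tau N\}.
\]
Since $\kappa$ is badly approximable, the angles $2\pi\kappa a$ with $1\le a\le\tau N$
are $C_1/(\tau N)$-dense in $\T$. Let
\[
Z=\{y:(\varrho,y'')\in E,\ |\varphi|\le C_1/(\tau N)\},
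\]
and let $Z_0$ be a maximal $\ell$-separated subset of $Z$. It has
$O(\ell^{1-\alpha}/(\tau N))$ points. Define
\[
F(y)=\sum_{y_0\in Z_0}\e^{-|y-y_0|^2/(2\ell^2)},\qquad H=-\Delta_y+N^2|y|^2,\qquad
B^2=\frac{\ell^{n-\alpha}}{\tau N}.
\]
Then $F\ge\e^{-1/2}$ on $Z$, and $\|H^jF\|_2\le C_jN^{2j}B$ for all integers $j\ge0$.

Under $\e^{-\ii tH}$, each term of $F$ remains a Gaussian. Its center is
$y_0\cos2Nt$, and its width is
\[
\big(\ell^2\cos^22Nt+(N\ell)^{-2}\sin^22Nt\big)^{1/2}\le N^{-\eps}.
\]
As $|y_0|\le3$, the function $\e^{-\ii tH}F$ and all its derivatives are negligible for
$|y|\ge4$, uniformly in $t$.

Let $\mathcal R_\varphi$ be the rotation through $\varphi$ in the plane $(y_1,y_2)$.
Take $\chi\in C_0^\infty(\{|y|<5\})$ equal to $1$ for $|y|\le4$, and set
\[
U(\theta,y,t)=\chi(y)\e^{\ii N\theta-\ii N^2t}
(\e^{-\ii tH}F)(\mathcal R_{-2\kappa Nt}\,y).
\]
By (\ref{metrictwo}), $(\ii\partial_t+\mathcal L)U$ consists only of terms in which
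$\chi$ is differentiated. It is therefore negligible in every Sobolev norm. Next,
$\|H^j\cdot\|_2$ is conserved by $\e^{-\ii tH}$, and by scaling it controls the
derivatives of order $2j$ uniformly in $N$. By interpolation,
$\|U(\cdot,t)\|_{H^\sigma}\le C_\sigma N^\sigma B$ for all $\sigma\ge0$. With
$f=U(\cdot,0)/v$, identity (\ref{conjugate}) and Duhamel's formula give
\begin{equation}\label{error}
\|f\|_{H^s}\le CN^sB,\qquad
\|S_tf-U(\cdot,t)/v\|_{H^\sigma}\le C_\sigma\tau N^\sigma B\quad(t\in\mathcal T).
\end{equation}

The eigenvalues of $H$ are $N(2j+n-1)$, so $\e^{-\ii tH}=\pm\mathrm{Id}$ at
$t=\pi a/N$. At that time $|U|=F(\mathcal R_{-2\pi\kappa a}\,y)$ on the support of
$\mu$. By the choice of $Z$,
\[
\max_{t\in\mathcal T}|U|\ge\e^{-1/2}\qquad\text{on }\operatorname{supp}\mu .
\]
On the other hand, (\ref{trace}) and (\ref{error}) with $2\sigma=n-\alpha+\eps$ give
\[
\sum_{t\in\mathcal T}\|S_tf-U(\cdot,t)/v\|_{L^2(\mu)}^2
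\le C\tau N\cdot\tau^2N^{2\sigma}B^2=C\tau^2N^{(n+1-\alpha)\eps}\le CN^{-n\eps}.
\]
Thus $\max_{\mathcal T}|S_tf|\ge c>0$ outside a set of $\mu$-measure $O(N^{-n\eps})$.

Finally, $B^2=N^{-(n+1-\alpha)+(2n-\alpha)\eps}$. Since $2s<n+1-\alpha$, we can choose
$\eps$ so small that $N^sB\le N^{-2\eps}$. For $N$ large, the function $N^\eps f$ and
the set $\mathcal T$ have the required properties.
\qed

\end{document}
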